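\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\aff}{\mathbb A}
\newcommand{\Oh}{\mathcal O}
\newcommand{\sG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Abar}{\overline A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The largest family of Gorenstein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
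\maketitle

\begin{abstract}
Gorenstein algebras of length $r$ form a moduli space that is irreducible
for small $r$, but in general has nonsmoothable components. The standard
one comes from cubic forms, and gives a lower bound of about $r^3/48$ for
the dimension; Poonen's estimate for all commutative algebras gives an
upper bound of about $2r^3/27$. We determine the dimension exactly for
all large $r$, in every characteristic. The moduli stack has dimension
$e(e+1)(e-7)/6-1$, where $e=\lfloor r/2\rfloor-1$, and has just one
component of this dimension. Its general member has Hilbert function
$(1,e,e,1)$, with one extra reduced point if $r$ is odd. The proof counts
multiplication tables over finite fields, using self-duality to confine
most of the parameters to a single cubic form.

In Section~\ref{sec:appl} we deduce the dimension of the Gorenstein locus
of the Hilbert scheme of $r$ points, and of the $r$th cactus variety of a
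Veronese variety, when $r$ is large and there are enough variables.
\end{abstract}

\section{The theorem}

Let $k$ be a field. A \emph{Gorenstein algebra of length $r$} is a
commutative unital $k$-algebra $V$ of dimension $r$ having a linear form
$\lambda$ for which the pairing $\lambda(xy)$ is nondegenerate. The
multiplication tables on $k^r$ with this property are the $k$-points of a
scheme $\sG_r$ of finite type over $\Z$, open in the scheme of based
algebras of Poonen \cite{P}. The moduli stack is $[\sG_r/\GL_r]$.

Set
\[
 e=\lfloor r/2\rfloor-1 \quad\hbox{and}\quad
 \mu(r)=\frac{e(e+1)(e-7)}{6}-1 .
\]
For even $r\ge4$, we say that $V$ has \emph{cubic type} if it is local
with residue field $k$ and Hilbert function $(1,e,e,1)$. For odd $r\ge5$,
cubic type means $V=V_0\times k$ with $V_0$ of cubic type. Our aim is to
show that these algebras outnumber all the others.

Over $k=\F_q$, the \emph{mass} of a class of algebras of dimension $r$,
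possibly with extra structure, is the sum of $1/|\Aut|$ over its
isomorphism classes. This equals the number of structures of that class
on $k^r$, divided by $|\GL_r(k)|$. Since
$\prod_{i\ge1}(1-q^{-i})\ge\frac14$, we have
$|\GL_r(k)|\ge\frac14q^{r^2}$, and $k^a$ has at most $4q^{h(a-h)}$
subspaces of dimension $h$. All constants in the estimates below are
absolute; in particular they do not depend on $q$.

It is convenient to remove the unit and the socle from a local algebra. A
\emph{metrised algebra} is a finite dimensional commutative associative
algebra $A$, not necessarily unital, with a nondegenerate symmetric
bilinear form such that
\[
 \tau(x,y,z)=\ip{xy}{z}
\]
is symmetric in all three arguments. Given the bilinear form, $\tau$ and
the multiplication determine one another. In any characteristic, the
symmetric trilinear forms on $k^h$ form a space of dimension
$\binom{h+2}{3}$.

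\begin{lemma}\label{lem:metr}
Let $r\ge2$. Consider pairs $(V,\lambda)$, where $(V,\fm)$ is a local
Gorenstein algebra of length $r$ with residue field $k$, and $\lambda$ is
a linear form with $\lambda(1)=0$ and $\lambda(\soc V)\ne0$. Then
\[
 A=\fm/\soc V,\qquad \ip xy=\lambda(xy)
\]
defines an equivalence between the groupoid of such pairs and that of
nilpotent metrised algebras of dimension $r-2$.
\end{lemma}

\begin{proof}
Every nonzero ideal contains the socle, so $\lambda(xy)$ is nondegenerate
on $V$. As $\fm^\perp=\soc V$, it is nondegenerate on $A$. Identify $A$
with $\fm\cap\ker\lambda$, and take $\sigma\in\soc V$ with
$\lambda(\sigma)=1$. Then $V=k\oplus A\oplus k\sigma$, and the product in
$V$ of $x,y\in A$ is $xy+\ip xy\sigma$. Conversely, for any nilpotent
metrised algebra, this formula and $\sigma A=\sigma^2=0$ define a local
algebra. It is associative because $A$ is associative and $\tau$ is
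symmetric. Its socle is $k\sigma$ because the form on $A$ is
nondegenerate.
\end{proof}

\begin{defn}
Let $A$ be a nilpotent metrised algebra of dimension $a$. Write
\[
 N=A^2\cap\Ann A \quad\hbox{and}\quad h=\dim N .
\]
The \emph{defect} of $A$ is $w=a-2h$. Over $\F_q$, we write $M(a,w)$ for
the mass of the nilpotent metrised algebras of dimension $a$ and
defect~$w$.
\end{defn}

\begin{rem}\label{rem:defect}
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The symmetry of $\tau$ gives $\Ann A=(A^2)^\perp$. Hence $N$ is the
radical of the form restricted to $A^2$, and also of the form restricted
to $\Ann A$. Moreover $N^\perp=A^2+\Ann A$. Thus
\[
 \Abar=N^\perp/N=(A^2/N)\oplus(\Ann A/N)
\]
has dimension $w$, and the two summands are orthogonal and nondegenerate.

\item Suppose that $a>0$. Then $w=0$ means that $A^3=0$ and
$\dim A^2=a/2$. In the notation of Lemma~\ref{lem:metr}, this says
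exactly that $V$ has cubic type. In general, the defect depends only on
the algebra $\fm/\soc V$, so we also call it the defect of $V$.
\end{enumerate}
\end{rem}

\begin{lemma}\label{lem:count}
Fix a nondegenerate symmetric bilinear form on $A=\F_q^a$, and an integer
$0\le\gamma\le a/2$. The number of multiplications that make $A$ a
metrised algebra generated by $\gamma$ elements is at most
\[
 q^{\,a^3/48-(a-2\gamma)^3/48+O(a^{11/4})}.
\]
\end{lemma}

The idea is to record a subalgebra $\Lambda$, its action on $A$, and the
multiplication modulo $\Lambda$. For a suitable $\Lambda$ this costs
little. The remaining freedom lives on $A/(\Lambda+\Lambda^\perp)$, which
has at most half the dimension of $A$.

\begin{proof}
Let $t=\lceil\sqrt a\,\rceil$, so that $a\le t^2\le4a$. Divide the
standard basis into at most $t$ blocks, each of at most $t$ vectors.

Given a multiplication, start from $\Lambda=0$. If $\Lambda$ and some two
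blocks (possibly equal) generate a subalgebra of dimension greater than
$\dim\Lambda+a^{3/4}$, replace $\Lambda$ by that subalgebra, and repeat.
This stops after at most $a^{1/4}$ steps. The final $\Lambda$ is
generated by a set $U$ of at most $2ta^{1/4}\le4a^{3/4}$ basis vectors.
For any two blocks, the products of their vectors span a subspace of
$A/\Lambda$ of dimension at most $a^{3/4}$.

Write $m_x$ for multiplication by $x$. We record the following data:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item generators $x_1,\dots,x_\gamma$ of $A$;
\item the set $U$ and the operators $m_u$ for $u\in U$;
\item the multiplication modulo $\Lambda$, as a map $A\times A\to
A/\Lambda$.
\end{enumerate}
There are at most $q^{a^2}$ possibilities for (i), and at most
$2^aq^{4a^{11/4}}$ for (ii). The data (ii) determine each product
$x=u_1\cdots u_j$ of elements of $U$, together with its operator
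$m_x=m_{u_1}\cdots m_{u_j}$. They therefore determine $\Lambda$, and
$m_x$ for every $x\in\Lambda$.

To specify (iii), for each ordered pair of blocks we give
$\lfloor a^{3/4}\rfloor$ vectors of $A/\Lambda$, and express the at most
$t^2$ products as linear combinations of them. This takes at most
$t^2a^{3/4}(a+t^2)\le20a^{11/4}$ scalars. In all, there are
$q^{O(a^{11/4})}$ possible records.

Now let $\tau$ and $\tau'$ have the same record, and set
$\theta=\tau'-\tau$. By (ii), $\theta$ vanishes when one argument lies in
$\Lambda$. By (iii), it vanishes when one argument lies in
$\Lambda^\perp$. So $\theta$ is a symmetric trilinear form on
\[
 Q=A/(\Lambda+\Lambda^\perp),\qquad\hbox{where}\quad \nu=\dim Q\le a/2 .
\]
Since the $x_i$ generate, the operators $m_{x_i}$ determine the whole
multiplication, by the argument just used for $U$. Hence for fixed
$\tau$, the form $\tau'$ is determined by the bilinear forms
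$\theta(x_i,-,-)$.

The linear map $\theta\mapsto(\theta(x_i,-,-))_i$ has as its kernel the
symmetric trilinear forms on $Q/\langle x_1,\dots,x_\gamma\rangle$. This
quotient has dimension at least $\nu'=\max(\nu-\gamma,0)$, so the map has
rank at most
\[
 \binom{\nu+2}3-\binom{\nu'+2}3=\frac{\nu^3-\nu'^{\,3}}6+O(a^2).
\]
Finally, $\nu^3-\nu'^{\,3}$ is a nondecreasing function of $\nu$, and
$\nu\le a/2$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $r_0$ such that the following hold for all
$r\ge r_0$.
\begin{enumerate}
\item[(a)] Over any finite field $\F_q$, the Gorenstein algebras of
length $r$ and cubic type have mass between $\frac12q^{\mu(r)}$ and
$8q^{\mu(r)}$. All the other Gorenstein algebras of length $r$ together
have mass at most
\[
 q^{\mu(r)-r^2/100}\quad\hbox{if $r$ is even,}\qquad
 33\,q^{\mu(r)-1}\quad\hbox{if $r$ is odd.}
\]
\item[(b)] Over any algebraically closed field,
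$\dim\sG_r=r^2+\mu(r)$. The closure of the locus of algebras of cubic
type is the only irreducible component of this dimension. If $r$ is even,
every other component is smaller in dimension by at least $r^2/100$.
\end{enumerate}
\end{theorem}

\paragraph{Step 1 -- large defect}
We claim that for all $a$ and $w$,
\begin{equation}\label{eq:large}
 M(a,w)\le q^{\,a^3/48-w^3/192+O(a^{11/4})}.
\end{equation}
Let $K$ be a complement to $N$ in $\Ann A$, and write $b=\dim K$ and
$g=\dim A^2/N$. By Remark~\ref{rem:defect}, (1), we have $w=b+g$, and $K$
is nondegenerate. Therefore $A=K\oplus A_1$, where $A_1=K^\perp$ is a
metrised algebra containing $A^2$, and $K$ multiplies everything to zero.
Now $A_1$ has dimension $a-b=2h+g$, and $A_1^2=A^2$ has dimension $h+g$.
Being nilpotent, $A_1$ is generated by $h$ elements.

There are at most $q^{2a^2}$ choices for the bilinear form and the
subspace $K$. For each of them, Lemma~\ref{lem:count} bounds the number
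of multiplications on $A_1$ by $q$ to the power
\[
 \frac{(a-b)^3-g^3}{48}+O(a^{11/4}).
\]
Since $(a-b)^3\le a^3-b^3$ and $b^3+g^3\ge w^3/4$, this proves
(\ref{eq:large}).

\paragraph{Step 2 -- small defect}
For small $w$ we need a bound without the error term $O(a^{11/4})$. Set
\[
 \delta(h)=\binom{h+2}3-h^2-\binom h2=\frac{h(h-1)(h-5)}6,
\]
so that $\mu(r)=\delta(e)-2e-1$. We prove that, with $a=2h+w$,
\begin{align}
 M(a,w)&\le16\,q^{\delta(h)+3w^2a}\quad\hbox{for $w\ge1$,}
 \label{eq:small}\\
 M(2h+1,1)&\le16\,q^{\delta(h)}.\label{eq:one}
\end{align}

First choose the subspace $N\subset k^a$, in at most $4q^{h(a-h)}$ ways.
Next choose a bilinear form for which $N$ is isotropic, in at most
$q^{\binom{a+1}2-\binom{h+1}2}$ ways. Fix a complement $X$ to $N^\perp$,
so that $\dim X=h$.

All products lie in $N^\perp$; write $x\circ y$ for the class of $xy$ in
$\Abar=N^\perp/N$. If $v\in N^\perp$ has class $\bar v\in\Abar$, then
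$\tau(x,y,v)=\ip{x\circ y}{\bar v}$. By symmetry, $\tau$ is determined by
the operation $\circ$ and the restriction of $\tau$ to $X$. There are at
most $q^{\binom{h+2}3}$ choices for the latter. Let $T$ bound the number
of possible operations $\circ$. Multiplying these numbers together and
dividing by $|\GL_a(k)|$ gives
\begin{equation}\label{eq:T}
 M(a,w)\le16\,q^{\delta(h)-hw-\binom w2}\,T .
\end{equation}

To bound $T$, note that associativity gives
$\ip{xy}{x'y'}=\ip{xx'}{yy'}$, that is,
\begin{equation}\label{eq:assoc}
 \ip{x\circ y}{x'\circ y'}=\ip{x\circ x'}{y\circ y'} .
\end{equation}
The values of $\circ$ span $B=A^2/N$, which has dimension at most $w$.
Hence there is a set $U$ of at most $2w$ standard basis vectors such that
the $u\circ u'$ with $u,u'\in U$ span $B$. The linear maps
$u\circ-\colon A\to\Abar$ for $u\in U$ thus determine $B$. By
(\ref{eq:assoc}), they also determine
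\[
 \ip{x\circ y}{u\circ u'}=\ip{x\circ u}{y\circ u'}
 \quad\hbox{for all $x,y\in A$.}
\]
Since $x\circ y\in B$ and $B$ is nondegenerate, they determine $\circ$.
Therefore $T\le2^aq^{2w^2a}\le q^{3w^2a}$, which proves
(\ref{eq:small}).

If $w=1$, take $v\in N^\perp\setminus N$ and write
$x\circ y=\beta(x,y)\bar v$. As $\ip{\bar v}{\bar v}\ne0$, equation
(\ref{eq:assoc}) says that the symmetric bilinear form $\beta$ has rank
at most~1. We have $\beta(v,v)=0$ because $A$ is nilpotent, and hence
$\beta(v,x)^2=\beta(v,v)\beta(x,x)=0$ for all $x$. So $\beta$ is a
symmetric form of rank at most~1 on the $h$-dimensional space
$A/N^\perp$. There are exactly $q^h$ such forms, and (\ref{eq:T}) gives
(\ref{eq:one}).

\paragraph{Step 3 -- local algebras}
Write $L_r(q)$ for the mass of the local Gorenstein algebras of length
$r$ with residue field $\F_q$. For $r\ge2$, each of them has
$(q-1)q^{r-2}$ linear forms $\lambda$ as in Lemma~\ref{lem:metr}.
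Therefore
\begin{equation}\label{eq:L}
 L_r(q)=\frac1{(q-1)q^{r-2}}\sum_wM(a,w),\quad\hbox{where $a=r-2$.}
\end{equation}
By (\ref{eq:large}), there is an absolute constant $C\ge1$ such that
\begin{equation}\label{eq:crude}
 L_r(q)\le q^{\,r^3/48+Cr^{11/4}}\le q^{2Cr^3}
 \quad\hbox{for all $r\ge1$.}
\end{equation}
We now take $r$ large and estimate the terms of (\ref{eq:L}) separately.

\emph{Defect $0$.} Here $a=2e$ and $N=N^\perp$. Any symmetric trilinear
form on $A/N$ defines a multiplication with values in $N$ and with
$A^3=0$, which is automatically associative. It satisfies
$A^2=\Ann A=N$ if and only if the trilinear form has zero radical. Let
$c_e$ be the number of such forms on $k^e$. There are at most $q^e$ lines
in $k^e$, and each lies in the radical of $q^{\binom{e+1}3}$ forms, so
\[
 1-q^{-\binom e2}\ \le\ c_e\,q^{-\binom{e+2}3}\ \le\ 1 .
\]
The number of choices of $N$ is
$|\GL_{2e}(k)|/(|\GL_e(k)|^2q^{e^2})$. For each of them, there are
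$|\GL_e(k)|\,q^{\binom{e+1}2}$ nondegenerate symmetric forms making $N$
isotropic. Thus the algebras of cubic type have mass
\begin{equation}\label{eq:K}
 K_e=\frac{c_e}{|\GL_e(k)|\,q^{\binom e2}(q-1)q^{2e}}
 =q^{\mu(r)}\cdot
 \frac{c_e\,q^{-\binom{e+2}3}}{(1-q^{-1})\prod_{i=1}^e(1-q^{-i})}\,.
\end{equation}
This lies between $\frac12q^{\mu(r)}$ and $8q^{\mu(r)}$. Taking the
product with $k$ changes neither the mass nor the value of $\mu$, so the
first assertion of (a) follows for both parities of $r$.

\emph{Defect $1$.} Here $r=2e+3$. By (\ref{eq:one}), this term of
(\ref{eq:L}) is at most $32q^{\delta(e)-2e-2}=32q^{\mu(r)-1}$.

\emph{Defect at least $2$.} Suppose first that $2\le w\le a/1000$. Then
$h\ge0.499a$ and $e-h=\lfloor w/2\rfloor\ge w/3$. For large $a$ and
$i\ge h$ we have
\[
 \delta(i+1)-\delta(i)=\frac{i(i-3)}2\ge\frac{a^2}{10}.
\]
Hence the exponent in (\ref{eq:small}) is at most
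\[
 \delta(e)-\frac{wa^2}{30}+\frac{3wa^2}{1000}
 \le\delta(e)-\frac{a^2}{20}.
\]
If $w>a/1000$, the exponent in (\ref{eq:large}) satisfies the same bound
for large $a$, because $\delta(e)=a^3/48+O(a^2)$. Summing over the at
most $a$ values of $w$, we find that for large $r$ the local algebras of
defect at least~2 have mass at most
\begin{equation}\label{eq:rest}
 q^{\mu(r)-r^2/25}.
\end{equation}
Adding the three contributions gives, in particular,
\begin{equation}\label{eq:fine}
 L_r(q)\le q^{\mu(r)+5}\quad\hbox{for all large $r$.}
\end{equation}

\paragraph{Step 4 -- arbitrary algebras}
A Gorenstein algebra over $\F_q$ is a product of local Gorenstein
algebras. Say that the $i$th factor has residue field of order $q^{f_i}$.
It contains a unique copy of this field; let $s_i$ be its dimension over
it. Then $\sum f_is_i=r$, and there are at most $4^r$ possible lists
$(f_i,s_i)$. The local $\F_q$-algebras with invariants $(f,s)$ have mass
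$L_s(q^f)/f$. So the algebras with a given list have mass at most
\begin{equation}\label{eq:prod}
 \prod_iL_{s_i}(q^{f_i}).
\end{equation}

Write $s=\max s_i$ and $j=r-s$. Fix $0<\eta\le1/100$ with
$2C\eta^2\le1/60$, and let $r$ be large. If $j>\eta r$, then by
(\ref{eq:crude}) the product (\ref{eq:prod}) is at most $q$ to the power
\[
 \frac{rs^2}{48}+Cr^{11/4}\le\frac{(1-\eta)^2r^3}{48}+Cr^{11/4}
 \le\mu(r)-\frac{r^2}{60}.
\]

Suppose next that $0<j\le\eta r$, excluding the case that $j=1$ and $r$
is odd. Then $\lfloor r/2\rfloor-\lfloor s/2\rfloor\ge j/3$. Raising the
value of $e$ from $i$ to $i+1$ raises $\mu$ by $i(i-3)/2-2$, which is at
least $r^2/10$ in this range. Hence $\mu(s)\le\mu(r)-jr^2/30$. The factor
with $s_i=s$ has $f_i=1$, and the others have total length $j$. By
(\ref{eq:fine}) and (\ref{eq:crude}), the product (\ref{eq:prod}) is at
most $q$ to the power
\[
 \mu(s)+5+2Cj^3\le\mu(r)+5-\frac{jr^2}{60}.
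\]
All the lists considered so far therefore contribute at most
$4^rq^{\mu(r)+5-r^2/60}$.

Two cases remain. If $j=0$, the algebra is local with residue field
$\F_q$, and Step~3 applies. If $j=1$ and $r$ is odd, it is
$V_0\times\F_q$, with $V_0$ local of even length $r-1$ and residue field
$\F_q$. Then $\mu(r-1)=\mu(r)$, and either $V_0$ has cubic type or it is
counted by (\ref{eq:rest}) for $r-1$. Adding up these estimates
proves~(a).

\paragraph{Step 5 -- from counting to dimension}
Fix a coordinate subspace $N$ of dimension $e$ in a space $A$ of
dimension $2e$. Consider triples consisting of a nondegenerate symmetric
form making $N$ isotropic, a symmetric trilinear form on $A/N$ with zero
radical, and an element of $\GL_r$. They form an open subscheme $P$ of an
affine space over $\Z$. Apply the construction of Lemma~\ref{lem:metr},
add a reduced point if $r$ is odd, and change basis by the element of
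$\GL_r$. This defines a morphism $P\to\sG_r$. Its image $\Sigma$ is
constructible. Each geometric fibre of $\Sigma$ over $\Z$ is irreducible,
and consists of the algebras of cubic type.

An algebra over $\F_q$ has cubic type if and only if it has cubic type
over $\overline\F_q$. Indeed, a local factor with a larger residue field
splits into several factors of equal length, whereas one with residue
field $\F_q$ stays local and keeps its Hilbert function. Thus (a),
multiplied by $|\GL_r(\F_q)|$, estimates the numbers of $\F_q$-points of
$\Sigma$ and of its complement.

By Lang and Weil \cite{LW}, a nonempty constructible set of dimension $D$
over $\F_p$ has $(c+o(1))q^D$ points, with $c\ge1$, as $q$ runs through
the powers of a suitable power of $p$. It follows that in every
characteristic $p>0$,
\[
 \dim\Sigma=r^2+\mu(r),\qquad
 \dim(\sG_r\setminus\Sigma)\le
 \begin{cases}
 r^2+\mu(r)-r^2/100&\hbox{for $r$ even,}\\
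 r^2+\mu(r)-1&\hbox{for $r$ odd.}
 \end{cases}
\]
The fibre dimension of a constructible set is constant on a dense open
subset of $\Spec\Z$, so the same statements hold in characteristic zero.
This gives (b), and Theorem~\ref{thm:main} is proved. \qed

\subsection*{The method of Sims, and earlier bounds}

Higman \cite{H} and Sims \cite{S} showed that the number of groups of
order $p^n$ is $p^{(2/27+o(1))n^3}$. The central device of Sims is to
find a small set of generators whose action controls most of the
structure. Poonen \cite{P} adapted it to show that the scheme of all
based commutative algebras of length $r$ has dimension
$\frac2{27}r^3+O(r^{8/3})$; see Blackburn and McLean \cite{BM} for the
count of finite rings. The choice of $U$ in Lemma~\ref{lem:count} is a
variant of the same device. What lowers the constant to $\frac1{48}$ is
the bilinear form, which turns knowledge of products modulo $\Lambda$
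into knowledge of the action of $\Lambda^\perp$. The exact value then
comes from Step~2.

The algebras of cubic type are among the compressed algebras of Iarrobino
\cite{I}, and the count of their parameters is classical. Szafarczyk
\cite{Sz} proved that in characteristic zero they give components for
$e=6$ and $e\ge8$. Thus the content of Theorem~\ref{thm:main} is the
upper bound for everything else. We know of no earlier upper bound for
$\dim\sG_r$ with a better leading term than Poonen's.

Casnati, Jelisiejew and Notari \cite{CJN} proved irreducibility for
$r\le13$, in characteristic other than 2 and 3. Bernardi, Jelisiejew,
Macias Marques and Ranestad \cite{BJMR} study the strata given by
Iarrobino's symmetric decomposition of the Hilbert function. The defect
is a much coarser invariant, and using it spares us from deciding which
decompositions occur. The passage to nonunital algebras in
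Lemma~\ref{lem:metr} is well known; compare \cite{HJNY}. For the
neighbouring problem of the dimension of commuting varieties of symmetric
pairs, see Pattanayak \cite{Pa}.

\section{Applications}\label{sec:appl}

In \ref{ssec:hilb} and \ref{ssec:cactus} the ground field is
algebraically closed, of any characteristic.

\subsection{The Hilbert scheme}\label{ssec:hilb}

Write $\Hilb_r^{\mathrm{Gor}}(\PP^n)$ for the open subscheme of the
Hilbert scheme parametrising Gorenstein subschemes of length $r$. Its
smoothable component has dimension $nr$.

\begin{cor}\label{cor:hilb}
For $r\ge r_0$ and every $n\ge1$,
\[
 \dim\Hilb_r^{\mathrm{Gor}}(\PP^n)\le nr+\mu(r),
\]
with equality if and only if $n\ge e$. In that case there is just one
component of maximal dimension, and its general member has cubic type.
\end{cor}

\begin{proof}
Every component is invariant under $\GL_{n+1}$, and so meets the open
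subset $\Hilb_r^{\mathrm{Gor}}(\aff^n)$. A subscheme of $\aff^n$ with a
basis of its coordinate ring is the same thing as a based algebra with
$n$ chosen generators. Hence the frame bundle over
$\Hilb_r^{\mathrm{Gor}}(\aff^n)$, a $\GL_r$-torsor, is an open subscheme
of $\sG_r\times\aff^{nr}$. An algebra of cubic type has $n$ generators if
and only if $n\ge e$. Now apply Theorem~\ref{thm:main}, (b), together
with the bound on $\dim(\sG_r\setminus\Sigma)$ in Step~5.
\end{proof}

\subsection{Cactus varieties}\label{ssec:cactus}

The $r$th \emph{cactus variety} $\kappa_r(n,d)$ of the $d$th Veronese
embedding of $\PP^n$ is the closure of the union of the linear spans of
its subschemes of length at most $r$; see Buczy\'nska and Buczy\'nski
\cite{BB}. It contains the $r$th secant variety, whose expected dimension
is $r(n+1)-1$.

\begin{cor}\label{cor:cactus}
For $r\ge r_0$ and all $n,d\ge1$,
\[
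 \dim\kappa_r(n,d)\le r(n+1)-1+\mu(r).
\]
Equality holds if $d\ge3$ and $n\ge r-1$, and also if $d\ge7$ and
$n\ge e$.
\end{cor}

\begin{proof}
Write $S_i$ for the space of forms of degree $i$ on $\PP^n$. A point in
the span of a finite scheme $Z$ is given by a composite
\[
 F\colon S_d\to H^0(\Oh_Z(d))\xrightarrow{\ \lambda\ }k .
\]
Trivialise $\Oh_Z(1)$. The quotient of $\Oh_Z$ by the largest ideal
contained in $\ker\lambda$ is Gorenstein, and $F$ still factors through
it. Adding reduced points, we see that $F$ lies in the span of a
Gorenstein scheme of length exactly $r$. Each such span has dimension at
most $r-1$, so Corollary~\ref{cor:hilb} gives the inequality.

For the equality, let $Z$ be a general member of the largest component.
The map $S_\ell\to H^0(\Oh_Z(\ell))$ is surjective for $\ell=1$ if
$n\ge r-1$, because we can choose affine coordinates that span $\Oh_Z$
together with~1. It is surjective for $\ell=3$ if $n\ge e$. Indeed, the
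local factor with Hilbert function $(1,e,e,1)$ has $\fm^4=0$, so is
spanned by polynomials of degree at most~3. It also lies on a cubic, so
that a general extra point imposes an independent condition. In both
cases of the statement, $d\ge2\ell+1$.

Surjectivity in degree $\ell$ implies surjectivity in all higher degrees.
It also makes the ideal $I_Z$ $(\ell+1)$-regular, so that
$(I_Z)_{\ell+1}$ cuts out $Z$. Take $\lambda$ general, so that
$\lambda(xy)$ is nondegenerate. Since $d-\ell-1\ge\ell$, we get
\[
 (I_Z)_{\ell+1}=\bigl\{f\in S_{\ell+1}\bigm|F(fS_{d-\ell-1})=0\bigr\}.
\]
Thus $F$ determines $Z$, and then also $\lambda$. The map
$(Z,[\lambda])\mapsto[F]$ is therefore injective on a variety of
dimension $nr+\mu(r)+r-1$.
\end{proof}

For even $r$ we have $\mu(r)=r(r-2)(r-16)/48-1$. So for $d=3$, $r\ge r_0$
and $n\ge r-1$, the lower bound for the cactus variety of cubics given in
\cite{BJMR}, Theorem~1 is its exact dimension when $r$ is even. When $r$
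is odd, the dimension is one more than that bound.

\subsection{Finite fields}

Theorem~\ref{thm:main}, (a) is uniform in $q$, so we may also fix the
field and let the length grow. For even $r\ge r_0$, multiplying
(\ref{eq:K}) by $|\GL_r(\F_q)|$ gives
\[
 |\sG_r(\F_q)|=\frac{q^{\,r^2+\mu(r)+1}}{q-1}\,\bigl(1+O(q^{-e})\bigr).
\]
A Gorenstein multiplication table on $\F_q^r$, chosen uniformly at
random, then defines a local algebra with Hilbert function $(1,e,e,1)$
with probability at least $1-2q^{-r^2/100}$.

\subsection{Small lengths and few variables}

Some lower bound on $r$ is necessary in Theorem~\ref{thm:main}. The
\'etale algebras form a component of $\sG_r$ of dimension $r^2$, whereas
$\mu(r)<0$ for $4\le r\le17$. The first positive value is $\mu(18)=11$.
Our constant $r_0$ is effective but enormous, because the term $w^3/192$
in (\ref{eq:large}) has to overtake $O(a^{11/4})$ already at $w=a/1000$.
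We do not know whether $\dim\sG_r=r^2+\mu(r)$ for every $r\ge18$. For
$n<e$, Corollary~\ref{cor:hilb} gives only an upper bound, and we have
not determined the dimension of the Gorenstein locus in that range.

\end{document}
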